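# Maximally Extendable Product Codes are Testable at Low Agreement

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the axis-parallel line test for tensor product codes when the acceptance probability is small. The previous analysis of this regime covered two variables and required a code length exponential in the degree. We prove that for a Reed–Solomon code of length $n$ and dimension $k$ with random evaluation points in a sufficiently large field, the test in $m$ variables has soundness error $O(m^2k/n)$. The test therefore works at constant rate for every constant agreement, and for $m=2$ the error is optimal up to a constant factor. Random linear codes inherit the bound with a logarithmic loss. For arbitrary evaluation points in an arbitrary field, we show that length $O(k^2)$ suffices for any fixed agreement and any fixed $m$, and that this order is necessary in characteristic two.

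## I. Introduction

The axis-parallel line test goes back to the first probabilistically checkable proofs [1], [2]. A prover assigns a univariate polynomial of degree less than $k$ to every axis-parallel line of a grid $[n]^m$. The verifier picks a random point and checks that the polynomials on the lines through it agree there. Polishchuk and Spielman [3] proved that for $m=2$ a grid of side $n=O(k)$ is enough: if the verifier accepts with probability close to $1$, then most of the polynomials come from one bivariate polynomial. The linear dependence of $n$ on $k$ made their nearly linear-size proofs possible. Their theorem is also the model for later work on the testability of product codes [4].

What can be concluded if the verifier accepts with probability only $1\%$? For tests that use planes or lines in *all* directions, a global polynomial with nontrivial agreement still exists [5], [6], [7]. These proofs rely on the abundance of directions. For the axis-parallel test, the closest earlier result is due to Chiesa, Manohar and Shinkar [8]. Using the Kővári–Sós–Turán theorem, they proved a low-agreement analog of the Polishchuk–Spielman theorem for $m=2$ and $n$ exponential in $k$. To our knowledge, it has remained open whether a polynomial or linear $n$ suffices, and no product code of constant rate was known to be testable in this way.

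Recent progress on product codes concerns high agreement. Kalachev and Panteleev [9] proved that any fixed number of random codes over a large field is product-expanding. Later work treats large prime fields [10] and Reed–Solomon codes [11], [12]. These results describe tables that are almost consistent, and they do not apply when most checks fail.

In this paper, we determine how large the grid must be at low agreement. For random evaluation points in a large field, $n=O(k/\varepsilon)$ suffices for agreement $\varepsilon$ in any fixed dimension. For arbitrary evaluation points, $n=O(k^2/\varepsilon^3)$ suffices, and an example in characteristic two shows that the exponent of $k$ cannot be lowered. Thus some condition on the points or the field is necessary at constant rate.

Our approach follows the key idea of [9]. There, an inequality between Hamming weights is restated as the extendability of certain subsets of the grid. Extendability is a rank condition, so it passes from one well-chosen code to every *maximally extendable* code, and random codes are maximally extendable by the Schwartz–Zippel lemma (see also [13]). We give such a restatement for low-agreement soundness. The well-chosen codes in [9] are locally testable codes. Ours is the Reed–Solomon code with algebraically independent evaluation points, and most of the work lies in analyzing it.

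That analysis exposes the generic points one at a time. This step is related to Villányi's argument in rigidity theory [14] and to the study of random Reed–Solomon codes by Levi, Mosheiff and Shagrithaya [15]. We also use a form of the divisibility lemma of [3], and an approximate version, for rational functions, of the list-decoding bound of Brakensiek, Gopi and Makam [16]. Both are proved below. Finally, we give a reduction from $m$ dimensions to two that loses only a factor $m^2$.

## II. Definitions and Main Results

Let $\mathcal C\subseteq\mathbb F^n$ be a linear code of dimension $k\ge1$. A *line* is an axis-parallel line of the grid $[n]^m$, where $m\ge 2$. The product code $\mathcal C^{\otimes m}$ consists of the functions $[n]^m\to\mathbb F$ whose restrictions to all lines belong to $\mathcal C$. For distinct $\alpha_1,\dots,\alpha_n\in\mathbb F$, the code $\mathrm{RS}_k(\alpha)$ consists of the evaluations of the polynomials of degree less than $k$. We identify its codewords, and those of its tensor powers, with polynomials.

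A *table* $g$ assigns a codeword $g_\ell\in\mathcal C$ to every line $\ell$. Its *agreement set* is the set of points at which the $m$ lines through the point give the same value. The density of this set is the *agreement* of $g$. A codeword $c\in\mathcal C^{\otimes m}$ *matches* a line $\ell$ if $c|_\ell=g_\ell$. It *explains* a point if it matches all $m$ lines through that point.

**Definition 1** (soundness error). The code $\mathcal C$ has *soundness error at most $\delta$ in dimension $m$* if for every table with agreement $\varepsilon>\delta$, some codeword of $\mathcal C^{\otimes m}$ explains at least a fraction $(\varepsilon-\delta)^m$ of the points.

In the next section we prove the following theorem.

**Theorem 2.** *Let $1\le k\le n$ and let $q$ be a prime power. Each of the following statements holds with probability at least $1-3n^32^{n^2}/q$.*

1. *For uniformly random $\alpha\in\mathbb F_q^n$, the points $\alpha_a$ are distinct and $\mathrm{RS}_k(\alpha)$ has soundness error at most $520\,m^2k/n$ in every dimension $m$.*
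2. *The code generated by a uniformly random $k\times n$ matrix over $\mathbb F_q$ is an $[n,k]$ MDS code with soundness error at most $520\,m^2(k/n)\log_2(2n/k)$ in every dimension $m$.*

As in [9], the field must be exponentially large. The next theorem, proved in the Appendix, has no such restriction.

**Theorem 3.**

1. *Over any field and for any distinct evaluation points, $\mathrm{RS}_k(\alpha)$ has soundness error $O\bigl(m^2(k^2/n)^{1/3}\bigr)$ in dimension $m$, with an absolute implied constant.*
2. *Let $n=4^s$ with $s\ge1$, let $k=\sqrt n/2+1$, and let $\alpha$ list all elements of $\mathbb F_n$. Then $\mathrm{RS}_k(\alpha)$ has a two-dimensional table with agreement at least $1/2$ for which no codeword explains more than $n$ of the $n^2$ points.*

We do not know whether $n=O(k)$ suffices at every fixed agreement for all evaluation sets in a prime field.

**Remark 4.** The exponent $m$ in Definition 1 is the right one. Split $[n]$ into $t$ equal intervals, and hence the grid into $t^m$ boxes. Put distinct constants on the boxes whose indices sum to $0$ modulo $t$. Every line meets exactly one such box, so we obtain a table of constants with agreement $1/t$. A constant codeword explains at most a fraction $t^{-m}$ of the points. A nonconstant Reed–Solomon codeword explains at most a fraction $mk/n$, because in some direction it is constant on at most that fraction of the lines.

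For $m=2$, the error in Theorem 2(1) is optimal up to a constant factor. Put $w(x)=\prod_{a<k}(x-\alpha_a)$. Take the lines with fixed $y$ from $y\,w(x)w(y)$, and the lines with fixed $x$ from $x\,w(x)w(y)$. The agreement is at least $1-(1-(k-1)/n)^2$. A codeword matches at most $k$ lines in each direction, so it explains at most $k^2$ points. Hence $\delta\ge (k-2)/n-k^2/n^2$, which is at least $k/(2n)$ when $8\le k\le n/4$.

## III. Proof of the Main Result

### A. Closed and Extendable Sets

Throughout, $\mathcal C$ is an MDS code, so a codeword is determined by any $k$ of its coordinates. A two-dimensional table consists of *columns* $c_a\in\mathcal C$ and *rows* $r_b\in\mathcal C$. It agrees at $(a,b)$ if $c_a(b)=r_b(a)$. We often view a set $S\subseteq[n]^2$ as a bipartite graph between columns and rows. A *block* is a rectangle $A\times B$ with $|A|,|B|\ge k$.

**Lemma 5.** *If a table agrees on a block $A\times B$, then a unique codeword of $\mathcal C^{\otimes2}$ matches all columns in $A$ and all rows in $B$.*

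*Proof.* Interpolate a codeword from a $k\times k$ subrectangle. It matches the $k$ rows and $k$ columns of that subrectangle. Every other row or column of the block agrees with it in $k$ positions, so it is matched too. ∎

Let $T(S)$ be the vector space of tables that agree on $S$. By Lemma 5,
$$\dim T(A\times B)=k^2+k(2n-|A|-|B|)\tag{1}$$
for every block, regardless of the MDS code.

**Definition 6** (closed and extendable sets). The *closure* $[S]$ is the set of points at which all tables in $T(S)$ agree. The set $S$ is *closed* if $[S]=S$. A subset $S$ of a block $A\times B$ is *extendable to that block* if $T(S)=T(A\times B)$.

This notion of extendability adapts that of [9] by imposing the code constraint also on lines that lie only partly in $S$. It is a form of bipartite rigidity [17], [18].

A point $p$ lies in $[S]$ if and only if $\dim T(S\cup\{p\})=\dim T(S)$. So the closed sets are determined by the function $S\mapsto\dim T(S)$, and they do not change under field extension. Every agreement set is closed. Over an infinite field, every closed set is an agreement set, since $T(S)$ is not a finite union of proper subspaces.

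A set is *block-diagonal* if it is a union of blocks, no two of which share a row or a column. The empty set counts as block-diagonal.

**Definition 7** (decomposable codes). The code $\mathcal C$ is *$\delta$-decomposable* if every closed set $S\subseteq[n]^2$ contains a block-diagonal set that misses at most $\delta n^2$ points of $S$.

### B. Proof Outline of Theorem 2

We first show that a decomposable code has small soundness error in every dimension (Lemma 8). Decomposability depends only on ranks, so it remains to establish it for one suitable code and then to specialize.

For the generic Reed–Solomon code, we show that an agreement set of large minimum degree contains a large block. Each new generic row either imposes many linear conditions on the columns, or its neighboring columns lie on one rational function. There is room for only a few rows of the first kind (Lemma 11). A transcendence degree count shows that few different rational functions occur (Lemma 9). One of them therefore serves many rows, which forces it to be a polynomial (Lemma 10). This gives the decomposition (Lemma 12).

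Random Reed–Solomon codes have the same closed sets as the generic one. Random linear codes may have other closed sets, but they inherit its extendable sets. For them we refine the decomposition until every piece is extendable (Lemma 13).

### C. From Two Dimensions to Many

**Lemma 8.** *Let $\mathcal C$ be a $\delta$-decomposable MDS code that contains a word with no zero coordinates. Then its soundness error in dimension $m$ is at most $m(m-1)\delta+mk/n$.*

*Proof.* After rescaling coordinates, we may assume that $\mathcal C$ contains the constant words. Fix a table $g$ with agreement set $S_0$ of density $\varepsilon$. Let $f_0(p)$ be the common value at $p\in S_0$. We construct sets $S_0\supseteq S_1\supseteq\dots\supseteq S_m$ and maps $f_j\colon S_j\to W_j$, where $W_j=\mathcal C^{\otimes j}$ and $W_0=\mathbb F$, with three properties.

(a) On every line in a direction $i\le j$, the map $f_j$ is constant.

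(b) On every line in a direction $i>j$, the map $f_j$ is the restriction of an element of $W_j\otimes\mathcal C$.

(c) The value of $f_j(p)$ at $(p_1,\dots,p_j)$ is $f_0(p)$.

These hold for $j=0$. Suppose they hold for some $j<m$. For each line $\ell$, choose $h_\ell\in W_j\otimes\mathcal C$ extending $f_j$ on $\ell\cap S_j$. Choose it constant if the direction of $\ell$ is at most $j$. Define $f_{j+1}(p)=h_\lambda$, where $\lambda$ is the line through $p$ in direction $j+1$. This map satisfies (c) and is constant in direction $j+1$.

Consider a plane $\Pi$ in directions $i$ and $j+1$, where $i\ne j+1$. In a basis of $W_j$, each coordinate of the words $h_\ell$ gives a table on $\Pi$ that agrees on $S_j\cap\Pi$, and hence on its closure. Choose a block-diagonal subset of this closure that misses at most $\delta n^2$ of its points. Delete the points of $S_j\cap \Pi$ outside this subset. Doing this for all such planes leaves a set $S_{j+1}$ with
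$$|S_j\setminus S_{j+1}|\le(m-1)\delta n^m.$$

A line $\ell\subset\Pi$ in direction $i$ meets at most one of the chosen blocks. By Lemma 5, some $u\in W_j\otimes\mathcal C\otimes\mathcal C$ matches all rows and columns of that block. Thus $f_{j+1}(p)=u(p_i,\cdot)$ for $p\in\ell\cap S_{j+1}$, which proves (b). If $i\le j$, then $u$ is constant on at least $k$ lines in direction $i$. So $u(a,\cdot)-u(a',\cdot)$ has $k$ zeros for all $a,a'$, and it vanishes. This proves (a).

Now $f_m$ is constant on every line. Discard the points of $S_m$ that lie on a line containing fewer than $k$ points of $S_m$. There are at most $mkn^{m-1}$ of them. Let $X_c$ be the set of remaining points with $f_m(p)=c$. By (c), the codeword $c$ agrees with $g_\ell$ in at least $k$ positions on each line $\ell$ through a point of $X_c$. Hence $c$ explains all of $X_c$.

Let $\mu_c$ be the density of $X_c$, and let $\pi_{c,i}$ be the fraction of lines in direction $i$ that meet $X_c$. Each line meets at most one of these sets. The Loomis–Whitney inequality [19] states that $\mu_c^{m-1}\le\prod_i\pi_{c,i}$. With the inequality of arithmetic and geometric means, it gives
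$$\sum_c\mu_c^{1-1/m}\le\frac1m\sum_i\sum_c\pi_{c,i}\le1.$$
Therefore
$$\max_c\mu_c^{1/m}\ge\sum_c\mu_c\ge\varepsilon-m(m-1)\delta-mk/n.\qquad∎$$

### D. Two Lemmas on Rational Functions

A rational function has *degree at most $d$* if its numerator and denominator both have degree at most $d$. The first lemma bounds how much the agreement sets of such functions with one word can overlap at generic points.

**Lemma 9.** *Let $K$ be a field, let $\alpha_1,\dots,\alpha_n\in K$ be algebraically independent over its prime field, and let $w\in K^n$. Let $R_1,\dots,R_L\in K(x)$ be distinct functions of degree at most $d$, where $d\ge1$. Let $N_i\subseteq[n]$ be such that $R_i(\alpha_a)=w_a$ for all $a\in N_i$. Then*
$$\sum_i|N_i|\le\Bigl|\bigcup_iN_i\Bigr|+8dL.$$

*Proof.* We may assume that $K$ is algebraically closed. Let $Y$ be the set of indices that lie in at least two of the sets. It suffices to find $i$ with $|N_i\cap Y|\le6d+2$, since we can then remove $N_i$ and use induction. Suppose that there is no such $i$.

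We build a set $J\subseteq[L]$, starting from the empty set. Call $a\in Y$ *known* if it lies in two sets $N_j$ with $j\in J$. As long as some $N_i$ with $i\notin J$ contains at most $2d$ known indices, add $i$ to $J$. Each step increases
$$\sum_{a\in Y}\min\bigl(2,\ |\{j\in J: a\in N_j\}|\bigr)$$
by at least $4d+3$. Hence, at the end, $(2d+1)|J|<|Y|$.

Write each $R_j$ with a monic denominator. Let $K_0\subseteq K$ be the algebraic closure of the field generated by the coefficients of the $R_j$ with $j\in J$. Its transcendence degree is at most $(2d+1)|J|$.

If $a$ is known, then $\alpha_a$ is a zero of a nonzero function $R_j-R_{j'}\in K_0(x)$. So $\alpha_a\in K_0$, and then $w_a\in K_0$. For $i\notin J$, consider the linear equations $P(\alpha_a)=w_aE(\alpha_a)$ at $2d+1$ known indices of $N_i$, where $\deg P,\deg E\le d$. They have a nonzero solution over $K$, and hence one over $K_0$. Any nonzero solution satisfies $P/E=R_i$, as one sees by cross-multiplying and counting roots.

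Thus all the $R_i$ lie in $K_0(x)$. It follows as above that $\alpha_a\in K_0$ for every $a\in Y$. This contradicts the bound on the transcendence degree. ∎

The second lemma is a variant of the divisibility lemma of Polishchuk and Spielman [3], with the same resultant argument.

**Lemma 10.** *Let $P,E\in\mathbb F[x,y]$ be coprime, with $E\ne0$ and with $x$-degrees at most $d$, where $d\ge k$. Suppose that*

- *$P(\alpha,y)=E(\alpha,y)c_\alpha(y)$ for more than $4d$ values $\alpha$, and*
- *$P(x,\beta)=E(x,\beta)r_\beta(x)$ for more than $4d$ values $\beta$,*

*where all $c_\alpha$ and $r_\beta$ are polynomials of degree less than $k$. Then $E$ is constant, and $P$ has degree less than $k$ in each variable.*

*Proof.* We may assume that $P\ne0$. Let $e_x,e_y$ be the degrees of $E$. Choosing $\alpha$ at which the leading $y$-coefficient of $P$ is nonzero gives $\deg_yP<e_y+k$.

Suppose that $e_y\ge\max(e_x,1)$. Consider the map $(U,V)\mapsto UE+VP$ on polynomials in $y$ with $\deg U<e_y+k$ and $\deg V<e_y$. It is given by a square matrix over $\mathbb F[x]$, which is nonsingular by coprimality. Its determinant has degree at most $(e_y+k)e_x+e_yd\le3de_y$. At each of the given values $\alpha$, the kernel contains all pairs $(-Vc_\alpha,V)$. So $\alpha$ is a root of multiplicity at least $e_y$, and there are at most $3d$ such values. This is a contradiction.

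Suppose that $e_x>e_y$. Use the same map on polynomials in $x$ with $\deg U<2d$ and $\deg V<e_x$. Its determinant is a nonzero polynomial in $y$ of degree at most $2de_y+e_x(e_y+k)\le4de_x$. Each given $\beta$ is a root of multiplicity at least $e_x$, which is again a contradiction.

So $E$ is constant and $\deg_yP<k$. Choosing $\beta$ at which the leading $x$-coefficient of $P$ is nonzero gives $\deg_xP<k$. ∎

### E. Generic Reed–Solomon Codes are Decomposable

In this subsection, $\Omega$ is an infinite field of characteristic $p$, and $\alpha_1,\dots,\alpha_n\in\Omega$ are algebraically independent over $\mathbb F_p$. We call $\mathrm{RS}_k(\alpha)$ the *generic* Reed–Solomon code. A table now consists of polynomials $c_a(y)$ and $r_b(x)$. It agrees at $(a,b)$ if $c_a(\alpha_b)=r_b(\alpha_a)$.

**Lemma 11.** *Let $A,B\subseteq[n]$ be disjoint, and suppose that a table agrees on $G\subseteq A\times B$. Put $N(b)=\{a:(a,b)\in G\}$. For all but at most $|A|/2$ rows $b\in B$, there are $P,E\in\Omega(y)[x]$ with $E\neq0$, $\deg_xE\le2k$ and $\deg_xP<3k$ such that*
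$$P(\alpha_a,y)=E(\alpha_a,y)\,c_a(y)\qquad\text{for all }a\in N(b).$$

*Proof.* Enumerate $B$ as $b_1,b_2,\dots$. Let $H_j$ be a parity-check matrix, with entries in $\mathbb F_p(\alpha_a:a\in A)$, for the evaluations at $(\alpha_a)_{a\in N(b_j)}$ of the polynomials of degree less than $3k$. Let $V_0$ be the space of tuples $u=(u_a)_{a\in A}$ of polynomials in $\Omega[y]$ of degree less than $k$. Put
$$V_j=\bigl\{u\in V_{j-1}: H_j\,(u_a(\alpha_{b_j}))_{a\in N(b_j)}=0\bigr\}.$$
For $0\le s\le2k$, the tuple $(\alpha_a^sc_a)_{a\in A}$ lies in every $V_j$. Indeed, its values on $N(b_j)$ at $y=\alpha_{b_j}$ are those of $x^sr_{b_j}(x)$.

The space $V_{j-1}$ has a basis defined over the field $K_j$ generated by the $\alpha_a$ with $a\in A$ and the $\alpha_{b_i}$ with $i<j$. In this basis, the map
$$u\mapsto H_j(u_a(y))_{a\in N(b_j)}$$
has a matrix $M_j(y)$ with entries in $K_j[y]$. Since $\alpha_{b_j}$ is transcendental over $K_j$, substituting it for $y$ preserves the rank. Hence
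$$\operatorname{rk}M_j(y)=\dim V_{j-1}-\dim V_j.$$
These ranks sum to at most $\dim V_0=k|A|$, so at most $|A|/2$ of them exceed $2k$.

If $\operatorname{rk}M_j(y)\le2k$, then the $2k+1$ vectors $H_j(\alpha_a^sc_a(y))_{a\in N(b_j)}$, for $0\le s\le2k$, are linearly dependent over $\Omega(y)$. The coefficients of a dependence form a nonzero polynomial $E$. The definition of $H_j$ then provides $P$. ∎

The next lemma is the main step. We state it for subrectangles because Lemma 13 applies it recursively.

**Lemma 12.** *Let $S$ be closed for the generic Reed–Solomon code, and let $I,J\subseteq[n]$. Then $S\cap(I\times J)$ contains a block-diagonal set that misses at most $260k(|I|+|J|)$ of its points.*

*Proof.* Put $v=|I|+|J|$, and fix a table with agreement set $S$. For a codeword $F$ of the product code, let $A_F\subseteq I$ and $B_F\subseteq J$ be the columns and rows that it matches. Then $A_F\times B_F\subseteq S$. Call $F$ *large* if $|A_F|,|B_F|\ge16k$.

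Apply Lemma 9 with $K=\Omega(y)$, $w_a=c_a(y)$ and $d=k$. For any $L$ distinct codewords it gives
$$\sum_F|A_F|-\Bigl|\bigcup_FA_F\Bigr|\le8kL,\tag{2}$$
and the same inequality holds for rows. It follows that there are finitely many large codewords, and that
$$\sum_{F\text{ large}}|A_F|\le2|I|,\qquad\sum_{F\text{ large}}|B_F|\le2|J|.\tag{3}$$
Let $U$ be the set of points of $S\cap(I\times J)$ that no large codeword explains.

**Step 1: The set $U$ is sparse.** We claim that $U$ has no nonempty subgraph $G$ of minimum degree at least $60k$ whose column set $A$ and row set $B$ are disjoint subsets of $[n]$. Suppose that it has one. By symmetry, we may assume that $|A|\le|B|$.

Lemma 11 gives at least $|A|/2$ rows $b$, each with a function $R_b=P/E\in\Omega(y)(x)$ of degree at most $3k$ in $x$. The denominator vanishes at no more than $2k$ of the points $\alpha_a$. So $R_b(\alpha_a)=c_a(y)$ for at least $58k$ columns $a\in N(b)$.

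If $L$ distinct functions occur, Lemma 9 gives $58kL\le|A|+24kL$. Hence $L\le|A|/(34k)$, and one function $R$ occurs for at least $17k$ rows. Write $R=P/E$ with $P,E\in\Omega[x,y]$ coprime. Their $x$-degrees are at most $3k$.

At least $58k$ columns satisfy $P(\alpha_a,y)=E(\alpha_a,y)c_a(y)$. For each row with $R_b=R$, the polynomial
$$P(x,\alpha_b)-E(x,\alpha_b)r_b(x)$$
has degree at most $4k$ and at least $58k$ roots, so it is zero. By Lemma 10 with $d=3k$, the function $R$ is a codeword. It is large and explains a point of $G$. This contradiction proves the claim.

Now split $[n]$ uniformly at random into $A'$ and $B'$. By the claim, all edges of $U\cap(A'\times B')$ can be removed by repeatedly deleting a vertex of degree less than $60k$. So there are at most $60kv$ such edges. Each off-diagonal point lies in $A'\times B'$ with probability $1/4$, and there are at most $v$ diagonal points in $I\times J$. Hence $|U|\le241kv$.

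**Step 2: Removing overlaps.** Order the large codewords as $F_1,F_2,\dots$ with $|B_{F_i}|$ nonincreasing. Assign each column to the first of them that matches it, and let $o_i$ be the number of columns that $F_i$ loses. By (2), we have $o_1+\dots+o_j\le8kj$ for every $j$. Summation by parts and (3) give
$$\sum_io_i|B_{F_i}|\le8k\sum_i|B_{F_i}|\le16k|J|.$$
Assign the rows in the same way, using the order by $|A_{F_i}|$. The resulting rectangles share no rows or columns, and together they have lost at most $16kv$ points.

Finally, discard the rectangles with a side smaller than $k$. This costs at most $kv$ points. The remaining set is block-diagonal and misses at most $258kv$ points. ∎

For a block $A\times B$, call $|A|+|B|$ its *size*. Put
$$\varphi(v)=260kv\max\bigl(1,\log_2(v/k)\bigr).$$

**Lemma 13.** *Let $S\subseteq I\times J$ be arbitrary, and put $v=|I|+|J|$. There are blocks $D_i\subseteq I\times J$, no two sharing a row or a column, that cover all but at most $\varphi(v)$ points of $S$ and such that each $S\cap D_i$ is extendable to $D_i$ for the generic Reed–Solomon code.*

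*Proof.* We use induction on $v$. If $v\le4k$ or $\min(|I|,|J|)<k$, then $|S|\le kv$ and no blocks are needed. If $I\times J\subseteq[S]$, we take this single block. In the remaining cases $v>4k$, so
$$\varphi(v')\le v'\bigl(\varphi(v)/v-260k\bigr)\qquad\text{for }v'\le v/2.\tag{4}$$

Suppose first that $[S]\cap(I\times J)$ contains a block of size greater than $v/2$. Take such a block $A\times B$ that is maximal under inclusion. Put $v'=v-|A|-|B|$, so that $1\le v'<v/2$.

A column in $I\setminus A$ contains fewer than $k$ points of $S$ in the rows $B$. Otherwise, for every table in $T(S)$, the codeword from Lemma 5 would match this column, and we could add it to the block. The same holds for rows. Discard these at most $kv'$ points, and apply induction to the parts of $S$ in $A\times B$ and in $(I\setminus A)\times(J\setminus B)$. By (4), the total loss is at most
$$\varphi(v-v')+\varphi(v')+kv'\le\varphi(v).$$

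If there is no such block, apply Lemma 12 to $[S]$. At a cost of $260kv$ points, we obtain blocks of size at most $v/2$ whose sizes sum to at most $v$. Apply induction to the part of $S$ in each of them. By (4), the total loss is again at most $\varphi(v)$. ∎

### F. Maximally Extendable Codes

It remains to pass to finite fields. We do so by the specialization argument of [9], [13].

Consider two families of codes in characteristic $p$. The first is given by Vandermonde generator matrices with parameters $\alpha_1,\dots,\alpha_n$. The second is given by arbitrary $k\times n$ generator matrices, whose entries are the parameters. Write each row and column of a table in terms of the generator matrix. Then $T(S)$ is the kernel of a matrix $M_S$ with $2kn$ columns, whose entries are polynomials over $\mathbb F_p$ in the parameters. Substituting values for the parameters cannot increase its rank.

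**Definition 14.** An $[n,k]$ MDS code is *maximally extendable in its family* if, for every $S\subseteq[n]^2$, the matrix $M_S$ has the same rank for this code as it has for indeterminate parameters.

By (1), such a code inherits every extendable set from every MDS code in its family, over any field of characteristic $p$.

**Lemma 15.** *In either family, uniformly random parameters in $\mathbb F_q$ give a maximally extendable code with probability at least $1-3n^32^{n^2}/q$.*

*Proof.* For each $S$, choose a nonzero minor of $M_S$ of maximal order. It has degree at most $2k^2n$. Multiply these $2^{n^2}$ polynomials together. In the first family, multiply also by the differences $\alpha_a-\alpha_b$ for $a<b$. In the second, multiply by all $k\times k$ minors of the generator matrix.

The result is a nonzero polynomial of degree at most $3n^32^{n^2}$. Wherever it does not vanish, the code is MDS and maximally extendable. The Schwartz–Zippel lemma completes the proof. ∎

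*Proof of Theorem 2.* We may assume that $q>3n^32^{n^2}$. Then every MDS code of length $n$ over $\mathbb F_q$ has a word with no zero coordinates, because fewer than $q$ hyperplanes cannot cover a vector space. By Lemma 15, it suffices to consider maximally extendable codes.

A maximally extendable Reed–Solomon code has the same closed sets as the generic one. By Lemma 12 with $I=J=[n]$, it is $(520k/n)$-decomposable. Lemma 8 gives part (1).

For part (2), let $\mathcal C$ be maximally extendable among all linear codes, and let $S$ be closed for $\mathcal C$. Take the blocks $D_i$ given by Lemma 13 with $I=J=[n]$. The sets $S\cap D_i$ are extendable for the generic Reed–Solomon code, and hence for $\mathcal C$. Since $S$ is closed for $\mathcal C$, it contains every $D_i$. So $\mathcal C$ is $\delta$-decomposable with
$$\delta=\varphi(2n)/n^2=520(k/n)\log_2(2n/k).$$
Lemma 8 applies again. ∎

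## Appendix: Arbitrary Evaluation Points

Here we prove Theorem 3. For the upper bound, we replace genericity by interpolation [20] and power series lifting, in the manner of [6], [7], [21]. Closed sets do not change under field extension, so we work over an algebraically closed field $\mathbb F$. Let $C$ be a sufficiently large absolute constant.

**Lemma 16.** *Let $0<\varepsilon\le1$ and $n\ge Ck^2/\varepsilon^3$. Suppose that a table for $\mathrm{RS}_k(\alpha)$ agrees on a nonempty graph $G$ of minimum degree at least $\varepsilon n$. Then some codeword explains a point of $G$ and matches at least $\varepsilon n/2$ rows or at least $\varepsilon n/2$ columns.*

*Proof.* Let $A$ and $B$ be the columns and rows of $G$. By symmetry, assume that $|A|\ge|B|\ge\varepsilon n$. Put $t=\lceil65/\varepsilon\rceil$ and $D=2tk$. By the choice of $C$,
$$\varepsilon n\ge64t^2k^2=16D^2.\tag{5}$$
We say that $Q(x,y,z)$ *vanishes on column $a$* if $Q(\alpha_a,y,c_a(y))=0$, and similarly for rows. We consider polynomials with $\deg_xQ,\deg_yQ<tk$ and $\deg_zQ<t$. Their restrictions to rows and columns have degree less than $D$. So if $Q$ vanishes on $D$ neighbors of a line, it vanishes on that line.

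**Step 1: Interpolation.** Sample each row of $B$ independently with probability $4D/(\varepsilon n)$. By Markov's inequality, at most $16D/\varepsilon$ rows are sampled with probability at least $3/4$. Each column has at least $4D$ sampled neighbors in expectation. By Chebyshev's inequality, it has fewer than $D$ with probability at most $1/8$. So there is a sample of at most $16D/\varepsilon$ rows in which at least half of the columns have $D$ or more neighbors.

Vanishing on the sampled rows imposes at most $16D^2/\varepsilon<t^3k^2$ linear conditions. Hence some nonzero $Q$ vanishes on these rows, and therefore on at least $|A|/2$ columns.

The factors of $Q$ that do not involve $z$ vanish on fewer than $tk\le|A|/4$ columns in total. So some irreducible factor $Q_0$, of $z$-degree $t_0\ge1$, vanishes on a set $A_0\subseteq A$ with
$$|A_0|\ge t_0|A|/(4t).$$
Let $B_0$ be the set of rows with at least $D$ neighbors in $A_0$. Then $Q_0$ vanishes on the rows in $B_0$. At most $D|B|\le D|A|$ edges join $A_0$ to the other rows. Thus, by (5), all but $2D|A|/(\varepsilon n)\le|A_0|/4$ columns of $A_0$ have at least $\varepsilon n/2$ neighbors in $B_0$. In particular, $|B_0|\ge\varepsilon n/2$.

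**Step 2: A nonsingular column.** Let $Q'$ be a nonzero partial derivative of $Q_0$. It is coprime to $Q_0$. So the ideal $(Q_0,Q')$ contains a nonzero polynomial in $x,y$ of individual degrees at most $2t_0tk$. We can take the resultant in $z$, or $Q'$ itself if it does not involve $z$. Hence $Q'$ vanishes on at most $2t_0tk$ columns of $A_0$ and at most $2t_0tk$ rows of $B_0$. By (5), this number is at most $|A_0|/4$ and is less than $|B_0|$.

Suppose that $\partial_zQ_0=0$. Differentiating along the lines shows that $\partial_xQ_0$ vanishes on all rows in $B_0$, and that $\partial_yQ_0$ vanishes on all columns in $A_0$. So all three derivatives are zero. This is impossible for an irreducible polynomial over an algebraically closed field.

Therefore $\partial_zQ_0\ne0$, and some column $a\in A_0$ has at least $\varepsilon n/2$ neighbors in $B_0$ and satisfies
$$\xi(y):=\partial_zQ_0(\alpha_a,y,c_a(y))\ne0.$$

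**Step 3: Lifting.** Write
$$Q_0(\alpha_a+x,\ y,\ c_a(y)+z)=\sum_{i,l}q_{il}(y)x^iz^l.$$
Here $\deg q_{il}<D$, $q_{00}=0$ and $q_{01}=\xi$. Substitute $x=\xi^2X$ and $z=\xi Z$, and divide by $\xi^2$. The equation $Q_0=0$ becomes
$$Z+\sum_{2i+l\ge2}q_{il}\,\xi^{2i+l-2}X^iZ^l=0.$$
It has a unique solution of the form $Z=\sum_{j\ge1}Z_j(y)X^j$. Comparing coefficients shows by induction that $Z_j$ is a polynomial of degree at most $(2j-1)D$.

By (5), more than $2D^2$ neighbors $b\in B_0$ of $a$ satisfy $\xi(\alpha_b)\ne0$. For each of them, uniqueness shows that this solution specializes at $y=\alpha_b$ to the one given by $z=r_b(\alpha_a+x)-c_a(\alpha_b)$. Thus $Z_j(\alpha_b)=0$ for all $j\ge k$. The degree bound now gives $Z_j=0$ for $k\le j\le D$.

Consequently, the polynomial
$$\zeta=c_a(y)+\sum_{1\le j<k}Z_j\,\xi^{1-2j}(x-\alpha_a)^j\in\mathbb F(y)[x]$$
satisfies $Q_0(x,y,\zeta)\equiv0$ modulo $(x-\alpha_a)^{D+1}$. The left side has $x$-degree less than $D$, so it is zero.

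By Gauss's lemma, $Q_0=Ez-P$ with coprime $P,E\in\mathbb F[x,y]$. Both $|A_0|$ and $|B_0|$ exceed $4tk$ by (5). Lemma 10 with $d=tk$ shows that $P/E$ is a codeword. It matches all lines in $A_0$ and $B_0$, which proves the lemma. ∎

*Proof of Theorem 3.* For part (1), put $\varepsilon=(Ck^2/n)^{1/3}$. We may assume that $\varepsilon\le1$. Fix a closed set and a table having it as its agreement set. Call a codeword *large* if it matches at least $\varepsilon n/2$ rows or at least $\varepsilon n/2$ columns.

By Lemma 16, the agreement points not explained by a large codeword form a graph with no nonempty subgraph of minimum degree at least $\varepsilon n$. So there are at most $2\varepsilon n^2$ of them.

Two distinct codewords match fewer than $k$ common rows. If $\lceil4/\varepsilon\rceil$ codewords each matched at least $\varepsilon n/2$ rows, then together they would match at least $2n-13k/\varepsilon^2>n$ rows. The same applies to columns. Hence there are at most $8/\varepsilon$ large codewords, and at most $64k/\varepsilon^2$ lines are matched by two of them.

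Remove these lines from the rectangles explained by the large codewords. Then discard the rectangles with a side smaller than $k$. This costs at most $64kn/\varepsilon^2+2kn\le\varepsilon n^2$ further points and leaves a block-diagonal set. The code is therefore $3\varepsilon$-decomposable, and Lemma 8 gives part (1).

For part (2), we use linearized polynomials, which also underlie the list-decoding lower bounds of [22]. Put $h=2^s$, so that $n=h^2$, and let
$$\tau(u)=u+u^2+u^4+\dots+u^{h/2}.$$
Index the rows and columns by $\mathbb F_n$, and define
$$r_b(x)=\tau(b^hx),\qquad c_a(y)=\tau(a^hy).$$
These polynomials have degree at most $h/2<k$. Since $(ab^h)^h=a^hb$, we have
$$r_b(a)+c_a(b)=\operatorname{Tr}_{\mathbb F_n/\mathbb F_2}(ab^h).$$
The right side is a nondegenerate $\mathbb F_2$-bilinear form, so it vanishes on at least half of the grid.

The points explained by a codeword form a rectangle $A\times B$ on which this form vanishes. The $\mathbb F_2$-spans of $A$ and $B$ are then orthogonal, so their dimensions sum to at most $2s$. Hence $|A||B|\le n$. ∎
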